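\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\End}{End}
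\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ind}{ind}

\title{Abelian groups, essential dimension and Weyl algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The essential dimension of a finite abelian $p$-group over a field containing the $p$-th roots of unity was computed by Florence and by Karpenko and Merkurjev. For groups of composite order there is a conjectural formula, in which the contributions of the different primes add up. We prove it for all abelian groups of order $p^a\ell^b$ over a class of valued fields. This class contains $\QQ_p(\mu_{p\ell})$, and it contains $\QQ(\mu_{p\ell})$ whenever $\ell$ is odd and $p^{\ell-1}\not\equiv1\pmod{\ell^2}$. Over the latter field the cyclic group of order $p^a\ell^b$ has essential dimension $p^{a-1}+\ell^{b-1}-1$. The proof degenerates a cyclotomic algebra to a Weyl algebra in characteristic $p$, where a large unipotent group of symmetries separates the two primes.
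\end{abstract}

\maketitle

\section{Introduction}

The essential dimension $\ed_k G$ of a finite group $G$ over a field $k$ is the number of independent parameters needed to define an arbitrary Galois extension with group $G$ \cite{BR}. If $G$ is abelian and $k$ contains enough roots of unity, it equals the rank $\rk G$, i.e.\ the least number of generators. Without these roots of unity it is not known in general, even for cyclic groups. The case of prime power order, over fields containing $\mu_p$, was solved by Florence \cite{Flo} for cyclic groups and by Karpenko and Merkurjev \cite{KM} for all $p$-groups. For composite order the expected answer is the following.

\begin{conjecture}\label{conj_main}
Let $G=\prod_i\ZZ/n_i$, where each $n_i>1$ is a prime power. Let $k$ be a field of characteristic zero containing $\mu_\pi$ for every prime $\pi$ which divides $|G|$. Then
\begin{equation}\label{eq_formula}
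\ed_kG=\rk G+\sum_i\big([k(\mu_{n_i}):k]-1\big).
\end{equation}
\end{conjecture}

For cyclic groups, the right hand side is the upper bound found by Wong \cite{Won}. Equality is predicted by the conjecture of Colliot-Th\'el\`ene, Karpenko and Merkurjev on the canonical dimension of Severi--Brauer varieties \cite{CKM}: see \cite{Won,Mer}, and \cite{Lot} for groups which are not cyclic. The case of algebras of degree $6$ is proved in \cite{CKM} by means of the classification of rational surfaces. The difficulty in going further is that the usual lower bounds also hold for the essential dimension at a single prime (see the discussion in \cite{Rei}). For an abelian group, such a bound cannot exceed the largest essential dimension of a Sylow subgroup, while Equation \ref{eq_formula} involves a sum over the primes.

In this paper we prove the formula when two primes contribute to the sum, under a local condition on the base field.

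\begin{theorem}[Theorem \ref{thm_main}]\label{thm_intro_1}
Let $G$ and $k$ be as in Conjecture \ref{conj_main}. Let $p\neq\ell$ be primes, and suppose that $\mu_{n_i}\subset k$ whenever $n_i$ is prime to $p\ell$. Assume that $k$ has a discrete valuation $v\colon k^\times\to\ZZ$, with residue field $\kappa$ of characteristic $p$, such that:
\begin{enumerate}
\item $v(\zeta-1)$ is prime to $p$ for some root of unity $\zeta\neq1$ in $k$ of $p$-power order;
\item $[\kappa(\mu_{n_i}):\kappa]=[k(\mu_{n_i}):k]$ whenever $n_i$ is a power of $\ell$.
\end{enumerate}
Then Equation \ref{eq_formula} holds.
\end{theorem}

Both conditions are always satisfied by $\QQ_p(\mu_{p\ell})$. For groups of order $p^a\ell^b$, the smallest field to which the conjecture applies is $\QQ(\mu_{p\ell})$. There we obtain:

\begin{theorem}[Corollary \ref{cor_cyclotomic}]\label{thm_intro_2}
Let $p\ne\ell$ be primes, with $\ell$ odd and $p^{\ell-1}\not\equiv1\pmod{\ell^2}$. Then Conjecture \ref{conj_main} holds over $\QQ(\mu_{p\ell})$ for every abelian group of order $p^a\ell^b$. In particular, for all $a,b\geq1$,
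\[
\ed_{\QQ(\mu_{p\ell})}\big(\ZZ/p^a\ell^b\big)=p^{a-1}+\ell^{b-1}-1.
\]
\end{theorem}

Two odd primes can be exchanged, so among them only the double Wieferich pairs are left out. We do not prove Conjecture \ref{conj_main} in full: our argument covers neither arbitrary base fields, nor the case in which three or more primes contribute to the sum.

As in \cite{BRV1,Flo,KM}, the lower bound reduces to the incompressibility of a product of Severi--Brauer varieties. We then pass to characteristic $p$. Reduction modulo $p$ has been applied to essential dimension before, for instance in \cite{BRV2} and, by means of finite flat group schemes, in \cite{FKW}. Here we choose a base change after which the cyclotomic $p$-tower has a purely inseparable residue extension of height one, and the $p$-primary algebras reduce to Weyl algebras. The splittings of a Weyl algebra are permuted by gauge transformations, which act with a dense orbit on the associated projective space. A form of the ``going down'' argument of Reichstein--Youssin and Koll\'ar--Szab\'o \cite{RY} then shows that these algebras contribute additively to the canonical dimension (Theorem \ref{thm_weyl}).

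\subsection{Organization of the paper}
In Section \ref{sec_prelim} we fix the notation, recall the upper bound and relate essential dimension to canonical dimension. Section \ref{sec_weyl} is devoted to Weyl algebras in characteristic $p$. In Section \ref{sec_degeneration} we construct the degeneration, and in Section \ref{sec_main} we prove the theorems above.

\section{Essential and canonical dimension}\label{sec_prelim}

\subsection{Notation and conventions}
Varieties are geometrically integral, and $\PP(V)$ is the space of lines in $V$. The Severi--Brauer variety of a central simple algebra $A$ is denoted by $\SB(A)$, so that $\SB(\End V)=\PP(V)$. The \emph{rank} of a rational map is the dimension of the closure of its image. The \emph{canonical dimension} $\cd X$ of a smooth projective variety $X$ over a field $K$ is the least rank of a rational map $X\dashrightarrow X$. Equivalently, it is the least transcendence degree over $K$ of an intermediate field of $K(X)/K$ over which $X$ has a point.

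Finite groups are regarded as constant group schemes. Thus, for $G$ abelian, $H^1(L,G)$ is the group of continuous homomorphisms from the absolute Galois group of $L$ to $G$. The number $\ed_kG$ is the least $d$ such that, for every field $L\supset k$, every class in $H^1(L,G)$ descends to an intermediate field of transcendence degree at most $d$ over $k$. It is also the least dimension of a faithful $G$-variety which is dominated by a faithful linear representation through an equivariant rational map \cite{BR}.

We will use the following standard fact. Let a cyclic group $G$ act faithfully on a vector space $V$ over a field $K$ of characteristic zero, and let $C\subset G$ be a subgroup acting by scalars. A class $\psi\in H^1(K,G/C)$ twists $\PP(V)$ into a Severi--Brauer variety $X$, and for every field $L\supset K$:
\begin{equation}\label{eq_lifting}
\psi_L\text{ lifts to }H^1(L,G)\quad\Longleftrightarrow\quad X(L)\neq\emptyset.
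\end{equation}
In fact, the obstruction to lifting lies in $H^2(L,C)$, which injects into $\Br(L)$, and its image is the class of $X_L$ up to sign.

\subsection{Preparatory lemmas}
The first lemma is due to Wong for cyclic groups \cite{Won}. We include a short proof.

\begin{lemma}\label{lem_upper}
In the setting of Conjecture \ref{conj_main}, $\ed_kG$ is at most the right hand side of Equation \ref{eq_formula}.
\end{lemma}

\begin{proof}
The group $G$ is a product of $\rk G$ cyclic groups, and essential dimension is subadditive on products. Hence we may assume that $n_1,\dots,n_m$ are pairwise coprime. Then $G$ acts by translations on the torus $S=\prod_iR_{k(\mu_{n_i})/k}\Gm$, which is open in a faithful representation. Consider the subtorus of dimension $m-1$
\[
S_0=\{(u_1^{n_1},\dots,u_m^{n_m}) : u_1\cdots u_m=1\}\subset\Gm^m\subset S.
\]
If a point of $S_0$ lies in $G$, then the $u_i$ are roots of unity of pairwise coprime orders with product $1$, so they all equal $1$. Therefore $G$ acts freely on $S/S_0$, which has the required dimension.
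\end{proof}

\begin{lemma}\label{lem_specialization}
Let $\Oc$ be a discrete valuation ring with fraction field $K$ and residue field $F$. Let $\Xc$ be a smooth projective $\Oc$-scheme with geometrically integral fibers. Then every rational map $\varphi\colon\Xc_K\dashrightarrow\Xc_K$ extends to the generic point of $\Xc_F$, and the induced map $\Xc_F\dashrightarrow\Xc_F$ has rank at most that of $\varphi$. In particular $\cd\Xc_F\leq\cd\Xc_K$.
\end{lemma}

\begin{proof}
The extension exists by the valuative criterion of properness. The closure in $\Xc$ of the image of $\varphi$ is projective and flat over $\Oc$. Hence the dimension of its special fiber is the rank of $\varphi$, and this fiber contains the image of the induced map.
\end{proof}

The next lemma adapts the valuation argument of \cite{BRV1,KM} to groups of composite order.

\begin{lemma}\label{lem_lower}
Let $G$ be a finite abelian group and $k$ a field of characteristic zero. Let $C\subset G$ be a subgroup containing $(\ZZ/\pi)^\rho$, where $\pi$ is a prime with $\mu_\pi\subset k$. Consider a field $K\supset k$, a class $\psi\in H^1(K,G/C)$ and a smooth projective $K$-variety $X$ such that \eqref{eq_lifting} holds for all $L\supset K$. Then $\ed_kG\geq\cd X+\rho$.
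\end{lemma}

\begin{proof}
Set $L=K(X)$ and choose a lift $\xi\in H^1(L,G)$ of $\psi_L$. The field $M=L(u_1,\dots,u_\rho)$ carries the lexicographic valuation $\nu$, with value group $\ZZ^\rho$ and residue field $L$. Let $\theta\in H^1(M,(\ZZ/\pi)^\rho)$ be the class given by the $\pi$-th roots of the $u_i$. Then $\xi'=\xi_M+\theta$ lifts $\psi_M$.

The class $\xi'$ descends to a subfield $N\subset M$ containing $K$, with $\trdeg_KN\leq\ed_kG$. We may take $N$ algebraically closed in $M$. Then $H^1(N,G/C)\to H^1(M,G/C)$ is injective, so the descended class lifts $\psi_N$, and $X(N)\neq\emptyset$. Since $X$ is projective, it has a point over the residue field $\overline N\subset K(X)$ of $\nu|_N$. Hence $\trdeg_K\overline N\geq\cd X$.

The class $\xi_M$ is unramified, so $\xi'$ maps the inertia group of $\nu$ onto $(\ZZ/\pi)^\rho$. Thus the image in $G$ of the inertia group of $\nu|_N$ contains $(\ZZ/\pi)^\rho$. In residue characteristic zero, this inertia group is topologically generated by $\rk\nu(N^\times)$ elements. It follows that $\rk\nu(N^\times)\geq\rho$, and Abhyankar's inequality gives
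\[
\trdeg_KN\geq\trdeg_K\overline N+\rk\nu(N^\times)\geq\cd X+\rho.\qedhere
\]
\end{proof}

Finally, we recall what is known for a single prime.

\begin{theorem}[Karpenko--Merkurjev]\label{thm_KM}
Let $\ell$ be a prime and $\kappa$ a field of characteristic different from $\ell$ containing $\mu_\ell$. Let $G'=\prod_j\ZZ/\ell^{b_j}$ with $b_j\geq 1$, let $C'$ be its $\ell$-torsion subgroup, and let the $j$-th factor act on $V'_j=\kappa(\mu_{\ell^{b_j}})$ by multiplication. Then there are a field $\kappa'\supset\kappa$ and a class $\psi'\in H^1(\kappa',G'/C')$ such that the twist $Y$ of $\prod_j\PP(V'_j)$ by $\psi'$ satisfies $\cd Y=\dim Y$.
\end{theorem}

\begin{proof}
A class $\psi'$ assigns a Brauer class $\beta(\chi)$ to every character $\chi=(\chi_j)$ of $C'$. By \cite[Theorem 4.4]{KM}, for a suitable $\psi'$ the index of $\beta(\chi)$ is the greatest common divisor of the dimensions of the representations of $G'$ over $\kappa$ on which $C'$ acts by $\chi$. For $\chi$ nontrivial this is $\max\{\dim V'_j:\chi_j\neq1\}$. The variety $Y$ has a point exactly over the fields which split the image of $\beta$. By \cite[Theorem 2.1]{KM}, $\cd Y$ is the minimum of $\sum(\ind\beta_j-1)$ over the bases $(\beta_j)$ of this image. The image is identified with the space of characters supported on the indices $j$ with $\dim V'_j>1$. Every basis can be ordered so that $\beta_j$ has nontrivial $j$-th coordinate, so the minimum is $\sum_j(\dim V'_j-1)$.
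\end{proof}

\section{Weyl algebras in characteristic \texorpdfstring{$p$}{p}}\label{sec_weyl}

\subsection{Setup and notation}

\begin{notation}\label{notation}
Fix a field $\kappa'$ of characteristic $p$ and positive integers $r_1,\dots,r_e$, with maximum $r$. Let
\[
F=\kappa'(x_1,\dots,x_r,\ t_{ij}),\qquad1\leq i\leq e,\quad1\leq j\leq r_i,
\]
be a purely transcendental extension. We call $A_i$ the $F$-algebra with generators $y_j,z_j$, for $1\leq j\leq r_i$, and relations
\begin{equation}\label{eq_weyl}
[y_j,y_h]=[z_j,z_h]=0,\qquad[z_j,y_h]=\delta_{jh},\qquad y_j^p=x_j,\qquad z_j^p=t_{ij}.
\end{equation}
It is obtained from the Weyl algebra by extending the center, and it is central simple of degree $p^{r_i}$ \cite{Rev}. We set $X=\prod_i\SB(A_i)$.
\end{notation}

The aim of this section is the following result.

\begin{theorem}\label{thm_weyl}
For every smooth projective variety $Y$ over $\kappa'$ one has $\cd(X\times Y_F)\geq\dim X+\cd Y$.
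\end{theorem}

\subsection{A space of splittings}
Consider the algebras
\[
V_i=\kappa'[\varepsilon_1,\dots,\varepsilon_{r_i}]/(\varepsilon_1^p,\dots,\varepsilon_{r_i}^p)
\]
with their derivations $\partial_j=\partial/\partial\varepsilon_j$, and set $P=\prod_i\PP(V_i)$. Let $Z_i$ be the vector space of closed one-forms, that is, of tuples $(\omega_{i1},\dots,\omega_{ir_i})$ of elements of $V_i$ with $\partial_j\omega_{ih}=\partial_h\omega_{ij}$. Define the affine space
\[
W=\mathbb A^r\times\prod_iZ_i.
\]
A point $w=(\eta,\omega)$ of $W$, with values in a $\kappa'$-algebra $R$, gives the following operators on $V_i\otimes R$:
\begin{equation}\label{eq_operators}
y_j(w)=\varepsilon_j+\eta_j,\qquad z_j(w)=\partial_j+\omega_{ij}.
\end{equation}

Two group schemes act on the $V_i$, and hence on $P$. The group of units $U=\prod_iV_i^\times$ acts by multiplication, and $\alpha_p^r$ acts by the substitutions $\tau_a\colon\varepsilon_j\mapsto\varepsilon_j+a_j$. Conjugation by either group preserves the shape of the operators \eqref{eq_operators}. This defines actions on $W$ by affine transformations:
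\begin{equation}\label{eq_action}
u\cdot(\eta,\omega)=\big(\eta,\ \omega_{ij}-u_i^{-1}\partial_ju_i\big),\qquad a\cdot(\eta,\omega)=\big(\eta+a,\ \tau_a\omega_{ij}\big).
\end{equation}
Both groups act trivially on $Y$. We call a rational map \emph{equivariant} if it is so for both $U$ and $\alpha_p^r$.

\begin{lemma}\label{lem_family}
A rational self-map $\varphi$ of $X\times Y_F$ induces an equivariant rational map
\[
\Phi\colon W\times P\times Y\dashrightarrow P\times Y
\]
which, as a self-map of $P\times Y$ over the field $\kappa'(W)$, has the same rank as $\varphi$.
\end{lemma}

\begin{proof}
The operators \eqref{eq_operators} satisfy the commutation relations of \eqref{eq_weyl}, because the forms are closed. They generate $\End(V_i)\otimes R$, since the algebra they generate contains all the $\varepsilon_j$, and therefore all the $\partial_j$. We have $y_j(w)^p=\eta_j^p$. Moreover, $\operatorname{ad}(z_j(w)^p)=\operatorname{ad}(z_j(w))^p$ kills every generator, so $z_j(w)^p$ is a scalar $t_{ij}(w)$.

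We obtain a morphism $W\to\Spec\kappa'[x,t]$, given by $x_j=\eta_j^p$ and $t_{ij}=t_{ij}(w)$. It is invariant under \eqref{eq_action}, since conjugation fixes scalars. It is dominant, since $t_{ij}(w)=\omega_{ij}^p$ when the $\omega_{ij}$ are constants. Thus $F\subset\kappa'(W)$, and over the generic point of $\Spec\kappa'[x,t]$ the operators \eqref{eq_operators} define isomorphisms $A_i\otimes R\simeq\End(V_i)\otimes R$.

Let $\iota_w\colon(X\times Y)_R\to(P\times Y)_R$ be the induced isomorphism. By the definition of the actions, $\iota_{\gamma w}=\gamma\circ\iota_w$ for every point $\gamma$ of $U$ or of $\alpha_p^r$. Hence $\Phi_w=\iota_w\circ\varphi\circ\iota_w^{-1}$ satisfies $\Phi_{\gamma w}=\gamma\circ\Phi_w\circ\gamma^{-1}$, as required.
\end{proof}

\begin{lemma}\label{lem_limit}
In the setting of Lemma \ref{lem_family}, there is an equivariant rational self-map of $P\times Y$, defined over $\kappa'$, whose rank is at most that of $\varphi$.
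\end{lemma}

\begin{proof}
The actions \eqref{eq_action} extend to the projective completion $\overline W$ of $W$. The linear part of the action of $U$ is trivial. The linear part of the action of $\alpha_p^r$ is trivial on $\mathbb A^r$. On $Z_i$ it is triangular in a basis of homogeneous forms, because $\tau_a$ changes such a form by closed forms of lower degree. Hence there is a chain of linear subspaces
\[
\overline W=S_0\supset S_1\supset\dots\supset S_n=\Spec\kappa',
\]
stable under both groups, where $S_1$ is the hyperplane at infinity and each $S_{m+1}$ is a hyperplane in $S_m$.

Set $\Phi_0=\Phi$, and suppose we have an equivariant map $\Phi_m\colon S_m\times P\times Y\dashrightarrow P\times Y$. Apply Lemma \ref{lem_specialization} to the local ring of $S_m$ at the generic point of $S_{m+1}$. It shows that $\Phi_m$ restricts to a rational map $\Phi_{m+1}$ on $S_{m+1}\times P\times Y$, and that the rank of $\Phi_{m+1}$ over $\kappa'(S_{m+1})$ is at most the rank of $\Phi_m$ over $\kappa'(S_m)$.

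Let us check that $\Phi_{m+1}$ is equivariant. For $\Gamma=U$ or $\Gamma=\alpha_p^r$, the scheme $\Gamma\times S_m\times P\times Y$ is irreducible and has no embedded points. The two maps $\Phi_m(\gamma s,\gamma q,y)$ and $\gamma\Phi_m(s,q,y)$ agree on a dense open subscheme of it, hence wherever both are defined. Since $S_{m+1}$ is $\Gamma$-stable, both are defined at the generic point of $\Gamma\times S_{m+1}\times P\times Y$, and the claim follows by restriction. The map $\Phi_n$ has the required properties.
\end{proof}

\begin{lemma}\label{lem_equivariant}
Every equivariant rational self-map of $P\times Y$ has rank at least $\dim P+\cd Y$.
\end{lemma}

\begin{proof}
Write the map as $(g_1,\dots,g_e,f)$, where $g_i$ takes values in $\PP(V_i)$ and $f$ in $Y$. The classes of units form a dense $U$-orbit in $P$. By $U$-equivariance,
\begin{equation}\label{eq_shape}
f(u,y)=f_0(y),\qquad g_i(u,y)=[u_i\cdot b_i(y)]
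\end{equation}
for a rational map $f_0\colon Y\dashrightarrow Y$ and nonzero elements $b_i\in V_i\otimes\kappa'(Y)$.

We claim that $b_i$ is a unit. Represent $g_i$ by a nonzero vector in $V_i\otimes\kappa'(P\times Y)$, and let $\Xi\subset V_i^\vee$ be the space of linear forms over $\kappa'$ which vanish on it. For $\xi\in\Xi$, equivariance under $\alpha_p^r$ gives
\[
\xi(\tau_ag_i)=0\quad\text{in}\quad\kappa'(P\times Y)[a_1,\dots,a_r]/(a_1^p,\dots,a_r^p).
\]
Taking the coefficient of $a_j$ we find $\xi\circ\partial_j\in\Xi$. Thus the annihilator of $\Xi$ is a nonzero subspace of $V_i$ stable under all the $\partial_j$. Such a subspace contains $1$, because all exponents in $V_i$ are smaller than $p$. Therefore the constant term of $g_i$ does not vanish identically, which proves the claim.

It follows from \eqref{eq_shape} that, for general $y$, the map sends $P\times\{y\}$ isomorphically onto $P\times\{f_0(y)\}$. Its rank is then the sum of $\dim P$ and the rank of $f_0$, and the latter is at least $\cd Y$.
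\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_weyl}]
Apply Lemmas \ref{lem_family}, \ref{lem_limit} and \ref{lem_equivariant} to a rational self-map of $X\times Y_F$ of least rank, and note that $\dim P=\dim X$.
\end{proof}

\section{Degeneration of cyclotomic algebras}\label{sec_degeneration}

Throughout this section we make the following hypothesis.

\begin{assumption}\label{ass_valuation}
The field $k$ has characteristic zero and carries a discrete valuation $v\colon k^\times\to\ZZ$ with residue field $\kappa$ of characteristic $p$. It contains a primitive $p^s$-th root of unity $\zeta$, with $s\geq1$, such that $v(\zeta-1)$ is prime to $p$.
\end{assumption}

We also fix a field $\kappa'\supset\kappa$ and the data of Notation \ref{notation}.

\subsection{The base change}

\begin{lemma}\label{lem_basechange}
There is a complete discrete valuation ring $\Oc$ dominating the valuation ring of $k$, with fraction field $K$, maximal ideal $\mathfrak m$ and residue field $F$, which has the following property. Set
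\[
E=K[u]/(u^{p^r}-\zeta),\qquad\zeta_j=u^{p^{r-j}}\in E\quad(0\leq j\leq r).
\]
Then, for $1\leq j\leq r$, one can write
\begin{equation}\label{eq_zeta}
\zeta_j=c_j-w_jy_j,\qquad c_j\in\Oc^\times,\quad0\neq w_j\in\mathfrak m,\quad y_j\in E,
\end{equation}
in such a way that for every $h\leq r$ the ring $\Oc[y_1,\dots,y_h]$ is free of rank $p^h$ over $\Oc$, with reduction $F[y_1,\dots,y_h]/(y_j^p-x_j)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 29.1]{Mat}, the valuation ring of $k$ is dominated by a complete discrete valuation ring with the same uniformizer and with residue field $F$. Adjoin a root of the uniformizer, of large order prime to $p$. We get a complete ring $\Oc_0$ with fraction field $K_0$, residue field $F$ and uniformizer $w$. Normalize the valuation by $v(w)=1$. Then $N=v(\zeta-1)$ is prime to $p$, it can be made as large as we wish, and $v(p)\geq(p-1)N$.

For $N$ large there are positive integers $m_1,\dots,m_r$ with
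\begin{equation}\label{eq_radii}
N/p<p^{r-1}m_r<\dots<p\,m_2<m_1<N.
\end{equation}
Set $w_j=w^{m_j}$, and lift each $x_j$ to a unit of $\Oc_0$, denoted by the same letter. Put $c_0=\zeta$, and choose $c_1,\dots,c_r$ in an algebraic closure of $K_0$ so that
\begin{equation}\label{eq_c}
c_j^p=c_{j-1}+w_j^px_j.
\end{equation}

We claim that $v(c_j-1)=N/p^j$. Assume this for $j-1$. By \eqref{eq_radii} we have $v(w_j^p)>N/p^{j-1}$, so $v(c_j^p-1)=N/p^{j-1}\leq N$. In particular $v(c_j-1)>0$. If $v(c_j-1)\geq v(p)/(p-1)$, the binomial formula would give $v(c_j^p-1)\geq pN$, which is false. Hence $v(c_j-1)<v(p)/(p-1)$. Then $v(c_j^p-1)=p\,v(c_j-1)$, and the claim follows.

The field $K=K_0(c_1,\dots,c_r)$ has degree at most $p^r$ over $K_0$, and it contains an element of valuation $N/p^r$. Since $N$ is prime to $p$, it is totally ramified. Therefore its ring of integers $\Oc$ has residue field $F$.

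Define $y_j$ by Equation \ref{eq_zeta}, and set $w_0=y_0=0$. We expand the relation $\zeta_j^p=\zeta_{j-1}$, use \eqref{eq_c} and divide by $w_j^p$, obtaining
\begin{equation}\label{eq_integral}
(-y_j)^p+x_j+\sum_{0<n<p}\binom pn\frac{c_j^{p-n}}{w_j^{p-n}}(-y_j)^n+\frac{w_{j-1}}{w_j^p}\,y_{j-1}=0.
\end{equation}
By \eqref{eq_radii} we have $(p-1)m_j<v(p)$, and $p\,m_j<m_{j-1}$ for $j\geq2$. So all the coefficients after the first two terms lie in $\mathfrak m$, and Equation \ref{eq_integral} reduces to $y_j^p=x_j$. Hence $\Oc[y_1,\dots,y_h]$ is spanned by the $p^h$ monomials with exponents smaller than $p$. These form a basis, because they span the $p^h$-dimensional algebra $K[\zeta_h]$ over $K$. The description of the reduction follows by comparing dimensions.
\end{proof}

\subsection{The Severi--Brauer schemes}
Set $\Ec_i=\Oc[y_1,\dots,y_{r_i}]$ and $\overline\Ec_i=\Ec_i/\mathfrak m\Ec_i$. The unit $\zeta_{r_i}\in\Ec_i$ generates a cyclic group $G_i$ of order $p^{s+r_i}$, which acts faithfully on $\Ec_i$ by multiplication. The elements acting by scalars form the subgroup $C_i=\langle\zeta\rangle$.

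\begin{proposition}\label{prop_degeneration}
For each $i$ there are a class $\psi_i\in H^1(K,G_i/C_i)$ and a Severi--Brauer scheme $\Xc_i$ over $\Oc$, whose generic fiber is the twist of $\PP(\Ec_i\otimes K)$ by $\psi_i$ and whose special fiber is $\SB(A_i)$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the schematic closure of $G_i/C_i$ in $\PGL(\Ec_i)$. It is a finite flat subgroup scheme of order $p^{r_i}$. We first determine its special fiber $\Lambda_F$.

For $j\leq r_i$, the element $\zeta_j$ belongs to $G_i$. By Equation \ref{eq_zeta}, its class in $\PGL(\Ec_i)$ is represented by $1-(w_j/c_j)y_j$. Let $f$ be a regular function on the affine scheme $\PGL(\Ec_i)$ which vanishes on $\Lambda$. Then
\[
0=f(\zeta_j)-f(1)\equiv-(w_j/c_j)\,df_1(y_j)\pmod{w_j^2},
\]
so $df_1(y_j)\in\mathfrak m$. Thus the class of multiplication by $y_j$ in $\End(\overline\Ec_i)/F$ lies in $\Lie\Lambda_F$. These $r_i$ classes are linearly independent. The Frobenius kernel of $\Lambda_F$ has order $p^{\dim\Lie\Lambda_F}$, while $\Lambda_F$ has order $p^{r_i}$. Therefore $\Lambda_F$ has height one, and its Lie algebra is spanned by the $y_j$.

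Now write $\partial_j$ for the derivation $\partial/\partial y_j$ of $\overline\Ec_i$. The algebra $\End(\overline\Ec_i)$ has the presentation \eqref{eq_weyl}, with $\partial_j$ in place of $z_j$ and $0$ in place of $t_{ij}$. Its automorphisms
\begin{equation}\label{eq_lambda}
y_j\mapsto y_j,\qquad\partial_j\mapsto\partial_j+a_j\qquad(a_j^p=0)
\end{equation}
form a subgroup $\alpha_p^{r_i}\subset\PGL(\overline\Ec_i)$, whose Lie algebra is also spanned by the $y_j$. Subgroups of height one are determined by their Lie algebras \cite[II, \S7, no.~4]{DG}, so this subgroup is $\Lambda_F$.

Consider the scheme $T=\Spec F[\sigma_1,\dots,\sigma_{r_i}]/(\sigma_j^p-t_{ij})$. It parametrizes the isomorphisms $A_i\to\End(\overline\Ec_i)$ of the form
\[
y_j\mapsto y_j,\qquad z_j\mapsto\partial_j+\sigma_j.
\]
By \eqref{eq_lambda}, $T$ is a $\Lambda_F$-torsor, and the twist of $\PP(\overline\Ec_i)$ by $T$ is $\SB(A_i)$.

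The torsor $T$ lifts to a $\Lambda$-torsor over $\Oc$. In fact, choose an embedding $\Lambda\subset\GL_n$ over $\Oc$. By Hilbert's Theorem 90, $T$ is the fiber of $\GL_n\to\GL_n/\Lambda$ over an $F$-point. This point lifts to $\Oc$, because $\GL_n/\Lambda$ is smooth and $\Oc$ is complete. We take for $\psi_i$ the generic fiber of the lifted torsor, and for $\Xc_i$ the twist of $\PP(\Ec_i)$ by the lifted torsor.
\end{proof}

\section{Essential dimension of abelian groups}\label{sec_main}

\begin{theorem}[Theorem \ref{thm_intro_1}]\label{thm_main}
Let $G=\prod\ZZ/n_i$ and $k$ be as in Conjecture \ref{conj_main}, let $p\neq\ell$ be primes, and let $k$ satisfy Assumption \ref{ass_valuation}. Suppose that $\mu_{n_i}\subset k$ whenever $n_i$ is prime to $p\ell$, and that $[\kappa(\mu_{n_i}):\kappa]=[k(\mu_{n_i}):k]$ whenever $n_i$ is a power of $\ell$. Then Equation \ref{eq_formula} holds.
\end{theorem}

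\begin{proof}
By Lemma \ref{lem_upper} we only need the lower bound. If $\zeta'$ is a primitive $p^{s+h}$-th root of unity, then $v(\zeta'-1)=v(\zeta-1)/p^h$. Since $v(\zeta-1)$ is prime to $p$, it follows that
\begin{equation}\label{eq_degree}
[k(\mu_{p^{s+h}}):k]=p^h\qquad(h\geq0).
\end{equation}
Write
\[
G=G_1\times\dots\times G_e\times G'\times D,
\]
where $G_i=\ZZ/p^{s+r_i}$ with $r_i\geq1$, the group $G'=\prod_j\ZZ/\ell^{b_j}$ is the Sylow $\ell$-subgroup, and $D$ is the product of the remaining cyclic factors. The factors of $D$ do not contribute to the sum in Equation \ref{eq_formula}.

Let $C'$, $\kappa'$, $\psi'$ and $Y$ be given by Theorem \ref{thm_KM}, applied to $G'$ over $\kappa$. By hypothesis,
\begin{equation}\label{eq_Y}
\cd Y=\sum_j\big([k(\mu_{\ell^{b_j}}):k]-1\big).
\end{equation}
With this field $\kappa'$, take $\Oc$, $K$ and $F$ as in Lemma \ref{lem_basechange}, and $C_i$, $\psi_i$ and $\Xc_i$ as in Proposition \ref{prop_degeneration}. (If $e=0$, then $F=\kappa'$ and we only need the first step of the proof of Lemma \ref{lem_basechange}.)

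Since $\Oc$ is complete, $\psi'_F$ lifts to an \'etale $G'/C'$-torsor over $\Oc$. Call $\widetilde\psi'$ its generic fiber. The representations $V'_j$ lift to $\Oc$ as well: take the ring of integers of the unramified extension of the completion of $k$ generated by $\mu_{\ell^{b_j}}$, and extend scalars. By twisting the corresponding product of projective spaces we obtain a smooth projective $\Oc$-scheme $\Yc$ with special fiber $Y_F$.

Set
\[
C=C_1\times\dots\times C_e\times C'\times D,\qquad\psi=(\psi_1,\dots,\psi_e,\widetilde\psi')\in H^1(K,G/C),
\]
and $\Xc=\Xc_1\times\dots\times\Xc_e\times\Yc$. Applying \eqref{eq_lifting} to each cyclic factor, we see that $\psi_L$ lifts to $H^1(L,G)$ if and only if $\Xc_K(L)\neq\emptyset$. The subgroup $C$ meets every cyclic factor of $G$ nontrivially, so it contains $(\ZZ/\pi)^{\rk G}$ for some prime $\pi$ dividing $|G|$. By Lemma \ref{lem_lower}, Lemma \ref{lem_specialization} and Theorem \ref{thm_weyl}, in this order,
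\[
\ed_kG-\rk G\ \geq\ \cd\Xc_K\ \geq\ \cd\Big(\prod_i\SB(A_i)\times Y_F\Big)\ \geq\ \sum_i(p^{r_i}-1)+\cd Y.
\]
By \eqref{eq_degree} and \eqref{eq_Y}, the last expression is the sum in Equation \ref{eq_formula}.
\end{proof}

\begin{corollary}[Theorem \ref{thm_intro_2}]\label{cor_cyclotomic}
Let $p\neq\ell$ be primes and $G=\prod_{i=1}^m\ZZ/p^{a_i}\times\prod_{j=1}^n\ZZ/\ell^{b_j}$, with $a_i,b_j\geq1$.
\begin{enumerate}
\item Equation \ref{eq_formula} holds for $G$ over $\QQ_p(\mu_{p\ell})$.
\item If $\ell$ is odd and $p^{\ell-1}\not\equiv1\pmod{\ell^2}$, then
\[
\ed_{\QQ(\mu_{p\ell})}G=\sum_{i=1}^mp^{a_i-1}+\sum_{j=1}^n\ell^{b_j-1}-\min(m,n).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases choose a valuation over $p$, and a primitive $p$-th root of unity $\zeta$. Then $\zeta-1$ is a uniformizer, so Assumption \ref{ass_valuation} holds with $s=1$ and $\kappa=\mathbb F_p(\mu_\ell)$. In the first case the extensions $k(\mu_{\ell^b})/k$ are unramified extensions of a local field, so their degrees equal their residue degrees. In the second case the hypothesis implies $|\kappa|\not\equiv1\pmod{\ell^2}$. Hence $|\kappa|$ has order $\ell^{b-1}$ modulo $\ell^b$, and
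\[
[\kappa(\mu_{\ell^b}):\kappa]=\ell^{b-1}=[k(\mu_{\ell^b}):k].
\]
We conclude by Theorem \ref{thm_main}, since $\rk G=\max(m,n)$.
\end{proof}

\begin{remark}
Essential dimension does not increase under extension of the base field, so the value in (2) is also a lower bound for $\ed_\QQ G$. For example, $\ZZ/72$ has essential dimension $6$ over $\QQ(\mu_3)$, and at least $6$ over $\QQ$. Its Sylow subgroups have essential dimensions $4$ and $3$ over $\QQ(\mu_3)$.
\end{remark}

\end{document}
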